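# Bounded domains with finite-volume quotients: Kazhdan's conjecture, tame domains and C¹ boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the finite-volume form of Kazhdan's conjecture: every bounded domain in $\mathbb C^n$ with a finite-volume quotient is the product of a bounded symmetric domain and a manifold with discrete automorphism group. If the domain is pseudoconvex and definable in $\mathbb R_{\rm an,exp}$ (for instance semialgebraic), we show that it is symmetric. If it is pseudoconvex with $C^1$ boundary, it is the ball. For compact quotients, a continuous boundary already forces symmetry.

## 1. Introduction

Throughout, $\Omega\subset\mathbb C^n$ is a bounded domain. We say that $\Omega$ has a *finite-volume quotient* if a discrete group $\Gamma\subset\operatorname{Aut}(\Omega)$ preserves a complete Kähler metric $g_0$ for which $\Gamma\backslash\Omega$ has finite volume. Torsion is allowed. This includes compact quotients, quotients of finite volume for the complete Kähler–Einstein metric, and free quotients that are quasi-projective (use a metric of Poincaré type). We call $\Omega$ *symmetric* if it is biholomorphic to a bounded symmetric domain.

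### Previous results

**Splitting.** Kazhdan conjectured that an irreducible bounded domain with a compact quotient and a non-discrete automorphism group is symmetric. The compact case is due to Nadel [N] and Frankel [F2]. Kuai, Liu and Wu [KLW] describe the finite-volume extension as a well-known open problem. They solve it for contractible domains with the uniform squeezing property.

**Tame domains.** Kollár and Pardon [KP, Question 25] asked whether a bounded semialgebraic domain with a compact quotient is symmetric. This was proved in a recent preprint of OpenAI [O], even for domains in singular affine varieties. Kollár and Pardon also asked for universal covers that are o-minimal but not semialgebraic [KP, §2].

**Boundary regularity.** A domain with a compact quotient is the ball if its boundary is $C^2$ (Wong [W], Rosay [R]) or $C^{1,1}$ (Zimmer [Z2]). Zimmer [Z1] proved Yau's conjecture that the same holds for pseudoconvex $C^2$ domains with finite-volume quotients. Pu and Wang [PW] treat piecewise $C^2$ boundaries. Convex domains are symmetric if they have a compact quotient (Frankel [F1]) or a finite-volume quotient [KLW].

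### New results

**Theorem A.** *If $\Omega$ has a finite-volume quotient, then $\Omega\cong S\times Y$, where $S$ is a bounded symmetric domain and $Y$ is a complex manifold with $\operatorname{Aut}(Y)$ discrete. Either factor may be a point.*

This settles the finite-volume problem with no assumption on the topology or the squeezing function of $\Omega$.

**Theorem B.** *Let $\Omega$ be pseudoconvex and have a finite-volume quotient.*

1. *If $\Omega$ is definable in $\mathbb R_{\rm an,exp}$, for example semialgebraic or subanalytic, then $\Omega$ is symmetric.*
2. *If $\Omega$ has $C^1$ boundary, then $\Omega$ is biholomorphic to the ball.*

**Theorem C.** *Let $\Omega$ have a compact quotient. Suppose that $\Omega$ is starlike, or that near each boundary point it is the region above the graph of a continuous function. Then $\Omega$ is symmetric. In particular, this holds for Lipschitz domains.*

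**Corollary D.**

1. *If $\Omega$ is semialgebraic and is a Galois cover of a quasi-projective manifold, then $\Omega$ is symmetric.*
2. *A Teichmüller space of finite dimension at least two is not biholomorphic to a bounded domain that is definable in $\mathbb R_{\rm an,exp}$ or has $C^1$ boundary.*

Both parts of Theorem B go beyond the results above even for compact quotients. We do not treat the singular ambient varieties allowed in [O], and we do not know whether Theorem C holds in finite volume.

### Method

Theorem B(1) and Corollary D(1) are analogues of the theorem of Friedman and Laza [FL, Theorem 1]: a semialgebraic horizontal subvariety of a period domain with a strongly quasi-projective quotient is Hermitian symmetric. Their proof has three ingredients. Tameness turns discrete symmetry into continuous symmetry. The continuous group splits off a symmetric factor. The theorem of the fixed part, which rests on a Liouville theorem for plurisubharmonic functions, removes the other factor.

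We work without a period domain or an ambient algebraic group. Lemma 2 resembles the theorem of the fixed part, and limits of translations play a role loosely like that of the Zariski closure of the monodromy group.

Several tools have precedents. Suprema over $\Gamma$ are combined with the Liouville property in [KLW, PW], and diffusion on covering spaces is used in [LS]. Rescaled translations go back to [F1]. Generic boundary strata, tame selection and analytic discs are used in [O] to construct a Siegel model. Here they are used to produce local self-maps.

**Conventions.** We write psh for plurisubharmonic. Vector fields are holomorphic. Flows and the Killing condition refer to the real field $X+\bar X$. By H. Cartan's theorem, $G=\operatorname{Aut}(\Omega)^0$ is a Lie group acting properly on $\Omega$. Its Lie algebra $\mathfrak g$ consists of the complete fields.

## 2. A theorem of the fixed part

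In §§2–3 we fix $\Gamma$ and $g_0$ as above and put $M=\Gamma\backslash\Omega$.

**Lemma 1.** *(a) Every bounded continuous $\Gamma$-invariant $g_0$-subharmonic function is constant. This applies in particular to psh functions.*

*(b) Let $\chi:\Gamma\to\mathbb R^\times$ be a character, $F\not\equiv0$ a bounded holomorphic function, and $h:\Omega\to\mathbb C^n$ a bounded holomorphic map. Then there are $\gamma_j\in\Gamma$ and points $x_j$ in a compact subset of $\Omega$ such that*
$$|\chi(\gamma_j)|\ge1,\qquad \inf_j|F(\gamma_jx_j)|>0,\qquad d(h\circ\gamma_j)_{x_j}\to0 .$$

*Proof.* (a) We may assume that the function $u$ is nonnegative. By completeness, the orbifold $M$ has an exhausting sequence of compactly supported cutoffs $\eta$ with $\sup|\nabla\eta|\to0$. Testing $\Delta u\ge0$ against $\eta^2u$ gives
$$\int_M\eta^2|\nabla u|^2\le4\int_Mu^2|\nabla\eta|^2\to0 .$$

(b) Let $P_t$ be the heat semigroup of $(\Omega,g_0)$ and $p_t$ its kernel. The function $u=1-\int_0^\infty e^{-t}P_t1\,dt$ is invariant, takes values in $[0,1]$, and satisfies $\Delta u=u$. By (a) it vanishes, so $P_t1=1$. Hence $P_tw\ge w$ for every bounded continuous subharmonic function $w$.

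Choose a closed ball $B\subset\Omega$ with pairwise disjoint $\Gamma$-translates on which $F$ has no zero. Let $\mu_t$ be the probability measure with density $\operatorname{vol}(B)^{-1}\int_Bp_t(x,\cdot)\,dx$. On invariant functions, $P_t$ is a self-adjoint semigroup on $L^2(M)$. With $e=1_{\Gamma B}$, the Cauchy–Schwarz inequality gives
$$\mu_t(\Gamma B)=\frac{\|P_{t/2}e\|^2_{L^2(M)}}{\operatorname{vol}B}\ge\frac{\operatorname{vol}B}{\operatorname{vol}M}=:4c .$$
Symmetry and invariance of $p_t$ give $\mu_t(\gamma B)=\mu_t(\gamma^{-1}B)$. So the set $A=\bigcup_{|\chi(\gamma)|\ge1}\gamma B$ has $\mu_t(A)\ge2c$.

Normalize $|F|\le1$. By truncation, $\int\log|F|\,d\mu_t\ge\min_B\log|F|$. Hence there is $L$ such that $A'=A\cap\{\log|F|\ge-L\}$ has $\mu_t(A')\ge c$ for all $t$.

The function $\sup|h|^2-|h|^2$ is nonnegative and superharmonic, so
$$\int_0^\infty P_t(\Delta|h|^2)\,dt\le\sup|h|^2 .$$
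Since $\Delta|h|^2$ is a positive constant times $|dh|_{g_0}^2$, we get $\int_0^\infty\!\int|dh|_{g_0}^2\,d\mu_t\,dt<\infty$. Therefore $\inf_{A'}|dh|_{g_0}=0$, which is the assertion. ∎

**Lemma 2.** *Let $k\ge1$. Suppose $\tau\in\mathfrak g^{\otimes k}$ satisfies $\gamma_*\tau=\chi(\gamma)\tau$ for all $\gamma\in\Gamma$ and some character $\chi$. Then the holomorphic tensor field on $\Omega$ defined by $\tau$ vanishes identically.*

*Proof.* Suppose $\tau(x_0)\ne0$. We smooth the inclusion $\Omega\to\mathbb C^n$ by Gårding's method. For $\phi\in C_c^\infty(G)$ and a right Haar measure, put
$$h(x)=\int_G\phi(g)\,g(x)\,dg .$$
This map is bounded and holomorphic. If $\phi$ is a sufficiently concentrated approximate identity, then $dh_{x_0}$ is invertible. For $X\in\mathfrak g$,
$$dh_x(X)=\int_G\frac{d}{dt}\Big|_{t=0}\phi(g\exp(-tX))\;g(x)\,dg$$
is also bounded on $\Omega$.

Thus $dh(\tau):\Omega\to(\mathbb C^n)^{\otimes k}$ is bounded, holomorphic and not identically zero. Let $F$ be a nonzero component. We have
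$$dh(\tau)(\gamma x)=\chi(\gamma)^{-1}\,d(h\circ\gamma)_x(\tau(x)).$$
This tends to zero along the sequence of Lemma 1(b), a contradiction. ∎

## 3. Proof of Theorem A

Suppose a volume form has local density $e^\varphi$, and that $g_{j\bar k}=\partial_j\partial_{\bar k}\varphi$ is a Kähler metric. The divergence $\operatorname{div}X=\partial_jX^j+X\varphi$ then satisfies
$$\partial_{\bar k}\operatorname{div}X=g_{j\bar k}X^j. \tag{1}$$
In this section we use the Bergman kernel form and the Bergman metric. The fields in $\mathfrak g$ are Killing and have purely imaginary divergence.

**Step 1: $\mathfrak g$ is semisimple.** Otherwise the last nonzero derived algebra of its radical is an abelian ideal $\mathfrak a$ preserved by $\Gamma$. Choose $x$ where the evaluation map $\mathfrak a\to T_x\Omega$ has maximal real rank, and let $O$ be its image.

We claim that this map is injective. Choose $X_1,\dots,X_k\in\mathfrak a$ whose values form a real basis of $O$. If $X\in\mathfrak a$ vanishes at $x$, then near $x$ we have $X=\sum f_iX_i$ with real smooth $f_i$ vanishing at $x$. So $\nabla X(x)$ has image in $O$. It kills $O$, because $[X,X_i]=0$ and $X(x)=0$. Being skew-symmetric with square zero, it vanishes. A Killing field with vanishing 1-jet is zero, so $X=0$.

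For $X,X'\in\mathfrak a$, identity (1) and the fact that the divergences are imaginary give
$$0=\operatorname{div}[X,X']=X\operatorname{div}X'-X'\operatorname{div}X=-\langle X,X'\rangle+\langle X',X\rangle .$$
The Hermitian Gram matrix of the vectors $X_i(x)$ is therefore real, so they are independent over $\mathbb C$. Then $\tau=X_1\wedge\dots\wedge X_k$ contradicts Lemma 2, with $\chi(\gamma)=\det(\gamma_*|_{\mathfrak a})$.

**Step 2: the orbits are complex.** Let $\mathfrak l$ be either $\mathfrak g$ or the sum of its compact simple ideals. Fix any $x\in\Omega$, and let $\mathfrak q$ be the kernel of the evaluation map $\mathfrak l_{\mathbb C}\to T^{1,0}_x\Omega$.

The Casimir tensor of $\mathfrak l$, dual to its Killing form $\mathsf B$, is $\Gamma$-invariant. By Lemma 2 it vanishes at $x$. This says that $\mathsf B$ vanishes on $\mathfrak q^\perp$, that is, $\mathfrak q^\perp\subset\mathfrak q$.

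A real element $N\in\mathfrak q^\perp$ therefore vanishes at $x$, so it generates a relatively compact group. Thus $\operatorname{ad}N$ is semisimple with imaginary eigenvalues, and $\mathsf B(N,N)=0$ forces $N=0$. It follows that $\mathfrak q^\perp\cap\bar{\mathfrak q}^\perp=0$. Hence $\mathfrak q+\bar{\mathfrak q}=\mathfrak l_{\mathbb C}$, and so $\mathfrak l+\mathfrak q=\mathfrak l_{\mathbb C}$.

The tangent space $\mathfrak l\cdot x$ is thus a complex subspace, for every $x$. A compact connected complex submanifold of $\mathbb C^n$ is a point, so $\mathfrak g$ has no compact ideals. Taking $\mathfrak l=\mathfrak g$ shows that every $G$-orbit is a complex submanifold.

**Step 3: the product structure.** We use Borel's theorem [B]: if a connected semisimple group acts effectively and transitively on a Kähler manifold by holomorphic isometries, then it has trivial centre, and the manifold fibres holomorphically, with compact connected fibres, over the symmetric space of the group, which is Hermitian.

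The kernel of the action of $G$ on an orbit is compact and normal, hence finite. Borel's fibres are compact complex submanifolds of $\Omega$, hence points. So every stabilizer is a maximal compact subgroup of $G$, and every orbit is a bounded symmetric domain.

Fix a stabilizer $K$. Its fixed set $Y$ is a closed complex submanifold of $\Omega$. All stabilizers are conjugate to $K$, and $K$ is its own normalizer. By the slice theorem for proper actions,
$$G/K\times Y\to\Omega,\qquad(gK,y)\mapsto gy$$
is a diffeomorphism. In particular $Y$ is connected.

Each $y$ induces an invariant complex structure on $S=G/K$. There are finitely many such structures, so this one is independent of $y$. The diffeomorphism is then holomorphic in each variable, hence biholomorphic.

Finally, a one-parameter group of automorphisms of $Y$ acts on $S\times Y$ as a subgroup of $G$. It therefore preserves every orbit $S\times\{y\}$ and is trivial. So $\operatorname{Aut}(Y)$ is discrete. ∎

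We record two consequences. First, $\Gamma$ normalizes $G$, so it acts holomorphically on $Y=G\backslash\Omega$. This action is cocompact if $M$ is compact.

Second, a pseudoconvex $\Omega$ has a unique complete Kähler–Einstein metric with $\operatorname{Ric}=-g$ [MY]. Its volume form is $G$-invariant, so it is a product of volume forms on $S$ and $Y$. The metric is then a product too. Thus $Y$ carries a complete Kähler–Einstein metric.

## 4. Inward vector fields

Let $(Y,g)$ be a connected complete Kähler–Einstein manifold with $\operatorname{Ric}=-g$. Divergences now refer to its volume form, so (1) holds. Call a field $Z$ *inward* if
$$u_Z:=-\operatorname{Re}\operatorname{div}Z\ge0 .$$
Put $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$, and let $\omega$ be the Kähler form. Differentiating (1) and the Einstein equation gives
$$\Delta u_Z=u_Z,\qquad \mathcal L_{Z+\bar Z}\,\omega=-2i\,\partial\bar\partial u_Z . \tag{2}$$

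**Lemma 3.** *(a) If holomorphic self-maps of $Y$ satisfy $\phi_t=\mathrm{id}+tZ+o(t)$ locally uniformly as $t\downarrow0$, then $Z$ is inward.*

*(b) If $u_Z\equiv0$, then $Z$ is complete. If $\operatorname{div}Z\equiv0$, then $Z=0$.*

*Proof.* By Yau's Schwarz lemma [Y, MY], a holomorphic self-map of $Y$ satisfies $\phi^*\mathrm{vol}\le\mathrm{vol}$. Differentiating at $t=0$ gives (a). If $u_Z=0$, then $Z$ is Killing by (2), hence complete. The last claim follows from (1). ∎

**Lemma 4.** *Suppose $\operatorname{Aut}(Y)$ is discrete.*

*(a) There is $\theta\in(0,\pi/2)$ such that $Z=0$ whenever $e^{i\theta}Z$ and $e^{-i\theta}Z$ are both inward.*

*(b) If $\operatorname{Aut}(Y)$ acts cocompactly, then every inward field is zero.*

*Proof.* We first show that each compact $L\subset Y$ has a constant $C$ such that
$$|\operatorname{div}Z|\le C\,u_Z\ \text{ on }L,\quad\text{for all inward }Z. \tag{3}$$
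Otherwise there are inward $Z_j$ and points $x_j\in L$ with $u_{Z_j}(x_j)/|\operatorname{div}Z_j(x_j)|\to0$. Normalize $|Z_j|+|\nabla Z_j|=1$ at $x_j$. Then $u_{Z_j}(x_j)\to0$. By (2), Harnack's inequality and elliptic estimates, $u_{Z_j}\to0$ in $C^\infty_{\rm loc}$. So $\mathcal L_{\xi_j}g\to0$ in $C^\infty_{\rm loc}$, where $\xi_j=Z_j+\bar Z_j$.

For any real field $\xi$, the tensor $\nabla^2\xi$ is the sum of a curvature term linear in $\xi$ and a term linear in $\nabla\mathcal L_\xi g$. Integrating along geodesics bounds $\xi_j$ on compact sets. A subsequence of $Z_j$ thus converges to a field $Z\ne0$ with $u_Z=0$. This field is complete, contradicting discreteness. This proves (3).

By Harnack's inequality and Lemma 3(b), a nonzero inward field has $u_Z>0$ everywhere.

(a) Take $L=\{o\}$, and choose $\theta\in(\pi/4,\pi/2)$ with $C\sin2\theta<1$. Put $a=-\operatorname{div}Z(o)$. The inequalities $\operatorname{Re}(e^{\pm i\theta}a)\ge0$ imply $\operatorname{Re}(e^{i\theta}a)\le|a|\sin2\theta$. Applying (3) to $e^{i\theta}Z$ gives $a=0$. Hence $Z=0$.

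(b) Automorphisms preserve $g$, so (3) now holds on all of $Y$. Suppose $Z\neq0$ is inward, and write $\operatorname{div}Z=-u+iv$. Then $b=\sup_Yv/u$ is finite. The field $Z'=(b-i)Z$ has $u_{Z'}=bu-v\ge0$, so it is inward. By (3),
$$u\le|\operatorname{div}Z'|\le C(bu-v).$$
Thus $v/u\le b-1/C$ everywhere, contradicting the definition of $b$. ∎

## 5. A criterion for symmetry

Let $P$ be the set of points of $\overline\Omega$ at which some strictly psh real quadratic polynomial has a local maximum relative to $\overline\Omega$. Then $P\subset\partial\Omega$. It is nonempty, since it contains the maximum points of $|z|^2$.

Each $p\in P$ has a *peak function*: a function $\psi\in C(\overline\Omega)$, psh on $\Omega$, with $\psi(p)=0$ and $\psi<0$ elsewhere. Indeed, if $q$ is the polynomial, take $\max(q-q(p)-\epsilon|z-p|^2,-\epsilon')$ near $p$ and $-\epsilon'$ elsewhere, with $0<\epsilon'\ll\epsilon\ll1$.

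**Definition.** Let $0\le\theta<\pi/2$. An open subset $U$ of a holomorphic coordinate chart of $\mathbb C^n$ is a *$\theta$-patch* if $\Omega\cap U$ is a disjoint union of finitely many open sets $W$, each admitting a vector $v$ and a number $r>0$ such that
$$(\overline W\cap U)+\lambda v\subset\Omega\qquad\text{for }0<|\lambda|\le r,\ |\arg\lambda|\le\theta. \tag{4}$$
Sums are computed in the chart. We also regard $v$ as a constant vector field there.

**Lemma 5.** *Let $U,W,v$ be as in the definition, and let $f_j\in\operatorname{Aut}(\Omega)$ converge to $f:\Omega\to\overline\Omega$. Let $D\subset f^{-1}(U)$ be open and connected. Suppose $x_0\in D$ satisfies $f_j(x_0)\in W$ for all $j$, and $f(x_0)\in\partial\Omega$. Fix a closed ball $B\subset D$ centred at $x_0$, and put $m_j=\sup_B|f_j^*v|$.*

*Then a subsequence of $X_j=f_j^*v/m_j$ converges on $D$ to a field $X\not\equiv0$ with $df(X)=0$. For small $\lambda$ with $|\arg\lambda|\le\theta$, there are holomorphic maps $\phi_\lambda:D\to\Omega$ with $\phi_\lambda=\mathrm{id}+\lambda X+o(\lambda)$ locally uniformly.*

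*Proof.* By connectedness, $f_j$ maps any given compact subset of $D$ into $W$ for large $j$.

We claim that $m_j\to\infty$. Otherwise, along a subsequence, the trajectory of $-f_j^*v$ from $x_0$ stays in $B$ for a fixed time $t\in(0,r]$. Then $f_j(x_0)-tv\in f_j(B)$, so $f(x_0)-tv\in\overline W\cap U$. Now (4) gives $f(x_0)\in\Omega$, which is false.

For $\lambda$ in the sector, consider the injective holomorphic maps
$$\phi^j_\lambda=f_j^{-1}\circ(f_j+\lambda v/m_j).$$
They are defined on any given compact subset of $D$ for large $j$, and take values in the bounded set $\Omega$. On a smaller ball about $x_0$ and for small $\lambda$ they are the flow of $X_j$, so $|\phi^j_\lambda-\mathrm{id}|\le|\lambda|$ there. By Montel's theorem and the identity principle, $\phi^j_\lambda\to\mathrm{id}$ locally uniformly on $D$ as $(j,\lambda)\to(\infty,0)$.

Translations preserve $v$, so
$$\phi^j_\lambda(x)-x=\lambda\Big(\int_0^1d\phi^j_{s\lambda}(x)\,ds\Big)X_j(x). \tag{5}$$
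On a given compact set, the matrix in parentheses is close to the identity for a fixed small $\lambda$ and all large $j$. Hence the $X_j$ are locally bounded. A subsequence converges to a field $X$ with $\sup_B|X|=1$ and $df(X)=\lim v/m_j=0$.

For small $\lambda$, the maps $\phi^j_\lambda$ converge near $x_0$ to the flow of $X$. So they converge on $D$, to a map $\phi_\lambda$. By Hurwitz's theorem its Jacobian has no zeros. Each value of $\phi_\lambda$ is then a value of $\phi^j_\lambda$ for large $j$, and so lies in $\Omega$. The expansion follows from (5). ∎

**Proposition 6.** *Let $\Omega$ be pseudoconvex and have a finite-volume quotient. If for every $\theta<\pi/2$ some $\theta$-patch meets $P$, then $\Omega$ is symmetric. If the quotient is compact, it suffices that some $0$-patch meets $P$.*

*Proof.* Identify $\Omega$ with $S\times Y$ by Theorem A. Write $z(s,y)\in\mathbb C^n$ for the point corresponding to $(s,y)$. Suppose $\dim Y>0$, and let $U$ be a $\theta$-patch containing $p\in P$. We construct a field $Z\ne0$ on $Y$ with $e^{\pm i\theta}Z$ inward. This contradicts Lemma 4.

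Let $\psi$ be a peak function at $p$. Choose $\eta>0$ so that the compact set $L=\{\psi\ge-2\eta\}$ lies in $U$. Choose $s_0$ with $\sup_y\psi(z(s_0,y))>-\eta$. With $m=\dim S$, put
$$J(y)=|\partial_{s_1}z\wedge\dots\wedge\partial_{s_m}z|(s_0,y),$$
and $J=1$ if $m=0$. This function is positive, and it is bounded by Cauchy's estimates. Define
$$w(y)=J(y)\exp\big(|z(s_0,y)|^2+N\psi(z(s_0,y))\big).$$
Then $w$ is bounded and $\log w$ is strictly psh. Fix $N>0$ so large that
$$\sup_Y J\cdot\exp\big(\sup_\Omega|z|^2-2N\eta\big)<\sup_Y w. \tag{6}$$

The maps $(s,y)\mapsto z(s,\gamma y)$, $\gamma\in\Gamma$, form a normal family. So the functions $w\circ\gamma$ are locally equicontinuous, and their supremum is continuous, psh and invariant. By Lemma 1(a) it is the constant $\sup w$.

Fix $y_0$, and choose $\gamma_j$ with $w(\gamma_jy_0)\to\sup w$. We may assume that the automorphisms $f_j(s,y)=z(s,\gamma_jy)$ converge to a map $f$. Note that they move only the second factor. By the maximum principle, $w\circ\gamma_j$ converges to the constant $\sup w$. This has three consequences.

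* The partial derivative $\partial_sf(s_0,y_0)$ is injective, since $J(\gamma_jy_0)$ stays away from zero.
* By (6), $f(\{s_0\}\times Y)\subset L$. Cauchy's estimates in $s$ are uniform in $y$, so $f(S'\times Y)\subset U$ for a small ball $S'$ about $s_0$.
* We have $f(s_0,y_0)\in\partial\Omega$. Otherwise $\gamma_jy_0$ would converge in $Y$ to a maximum point of $\log w$.

After passing to a subsequence, the points $f_j(s_0,y_0)$ lie in one of the sets $W$. Apply Lemma 5 with $D=S'\times Y$. Choose $(s',y')$ near $(s_0,y_0)$ where $X\ne0$ and $\partial_sf$ is injective. Since $df(X)=0$, the $Y$-component $Z$ of $X(s',\cdot)$ is nonzero at $y'$.

The maps $y\mapsto\operatorname{pr}_Y\phi_\lambda(s',y)$ are holomorphic self-maps of all of $Y$, and they equal $\mathrm{id}+\lambda Z+o(\lambda)$. By Lemma 3(a), $e^{\pm i\theta}Z$ are inward. ∎

**Proof of Theorem C.** Cocompactness makes the Kobayashi distance complete, so $\Omega$ is pseudoconvex.

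If $\Omega$ is locally the region above a continuous graph, vertical translation gives a $0$-patch at each boundary point. Proposition 6 applies.

Suppose $\Omega$ is starlike about $0$. For each $s$, the maps $y\mapsto\operatorname{pr}_Y(e^{-t}z(s,y))$, $t\ge0$, are self-maps of $Y$. By Lemmas 3(a) and 4(b), the $Y$-component of the radial field vanishes. So $\operatorname{pr}_Y$ is constant along rays, hence constant, and $Y$ is a point. ∎

## 6. Domains with C¹ boundary

If $\partial\Omega$ is $C^1$, the inner normal gives a $\theta$-patch at every boundary point, for every $\theta<\pi/2$. So Theorem B(2) follows from Proposition 6 and the next result.

**Proposition 7.** *If $\Omega$ is symmetric and has $C^1$ boundary, then it is biholomorphic to the ball.*

*Proof.* Let $F:\mathcal D\to\Omega$ be a biholomorphism from the Siegel realization
$$\mathcal D=\{(z,u)\in\mathbb C^k\times\mathbb C^{n-k}:\operatorname{Im}z-H(u,u)\in C\}.$$
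If $k=1$ this is the ball, so we must show that $k=1$. Put $\delta_t(z,u)=(tz,\sqrt t\,u)$. We use two classical results.

* By [KMO], the Lie algebra of complete fields on $\mathcal D$ is $\mathfrak g=\bigoplus\mathfrak g_\nu$, with $\nu\in\{0,\pm\frac12,\pm1\}$. Here $\delta_t^*$ acts on $\mathfrak g_\nu$ as $t^\nu$, and $\mathfrak g_{-1}=\mathbb R^k$ consists of the real translations in $z$.
* Let $\mathcal N$ be the nilpotent group of affine automorphisms acting simply transitively on the Shilov boundary. By [KS], for almost every $a\in\mathcal N$, the bounded maps $F\circ a\circ\delta_t$ converge locally uniformly to a constant as $t\to0$.

Fix $e\in C$. By Fubini's theorem, after composing $F$ with an element of $\mathcal N$, the maps
$$f_j(x)=F\big((\xi e,0)+\delta_{4^{-j}}x\big)$$
converge to a constant $q\in\partial\Omega$ for almost every $\xi\in\mathbb R$.

For $\operatorname{Im}\zeta>0$, let $b(\zeta):\mathbb C^n\to\mathbb C^k$ be the $z$-component of $(dF_{(\zeta e,0)})^{-1}$. It is surjective and holomorphic in $\zeta$. We show that $\Lambda^2b$ has nontangential limit $0$ at almost every $\xi$. Privalov's uniqueness theorem then gives $\Lambda^2b\equiv0$, so $k=1$.

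Fix $\xi$ as above. Choose a complex basis $v_1,\dots,v_n$ of vectors pointing strictly into $\Omega$ at $q$. Let $N_j$ be the largest of the supremum norms of the fields $f_j^*v_i$ on a fixed ball. By Lemma 5, transported to $\mathcal D$, the complex linear maps $v\mapsto f_j^*v/N_j$ form a precompact sequence, and every limit $L$ is nonzero.

By Lemmas 5 and 3(a), $L(v)$ is inward whenever $v$ points strictly into $\Omega$. By continuity, $u_{L(v)}=0$ for $v\in T_q\partial\Omega$. By Lemma 3(b), $L$ maps $T_q\partial\Omega$ into $\mathfrak g$ and kills the complex tangent space.

Choose a complex linear form $\ell$ with $T_q\partial\Omega=\{\operatorname{Im}\ell=0\}$. We have shown that, locally uniformly,
$$f_j^*v=\ell(v)(A_j+R_j)+o(N_j),\qquad A_j\in\mathfrak g_{-1},\quad R_j\in\bigoplus_{\nu>-1}\mathfrak g_\nu ,$$
with $|A_j|+|R_j|\asymp N_j$. Use a norm on $\mathfrak g$ for which the grading is orthogonal. Since $f_{j+1}=f_j\circ\delta_{1/4}$,
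$$|A_{j+1}|=4|A_j|+o(N_j),\qquad|R_{j+1}|\le2|R_j|+o(N_j).$$
If $|R_j|/|A_j|$ has a bounded subsequence, these relations force it to tend to $0$. Otherwise $|A_j|=o(|R_j|)$, and then $N_j=O(3^j)$.

The $z$-component of $f_j^*v$ at $(\zeta e,0)$ is $4^jb(\xi+4^{-j}\zeta)v$. In the second case, therefore, $b\to0$ nontangentially at $\xi$.

In the first case, uniformly for $\zeta$ in compact subsets of the upper half-plane,
$$b(\xi+4^{-j}\zeta)v=4^{-j}\big(\ell(v)A_j+o(|A_j|)\big),\qquad A_j\in\mathbb R^k. \tag{7}$$
Choose a standard basis vector $v$ with $\ell(v)\ne0$. By (7), the argument of the holomorphic function $\sum_{i=1}^k(b(\zeta)v)_i^2$ converges nontangentially at $\xi$.

Plessner's theorem says that at almost every boundary point, a holomorphic function either has a finite nontangential limit or maps every truncated Stolz angle onto a dense set. Discard the exceptional sets of the $n$ functions just considered. Our function then has a finite limit, so $4^{-j}|A_j|$ is bounded. The main term of (7) has rank one, so $\Lambda^2b\to0$ nontangentially at $\xi$. ∎

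## 7. Definable domains

"Definable" refers to $\mathbb R_{\rm an,exp}$. This structure is o-minimal and has analytic cell decomposition [DM]. We use the following standard facts [D]: definable choice, $C^r$ cell decomposition, the inequality $\dim(\overline A\setminus A)<\dim A$, and the fact that a definable set with empty interior is nowhere dense.

**Lemma 8.** *If $\Omega$ is definable, there is a definable biholomorphism $\Phi$ from a ball about $0\in\mathbb C^n$ onto an open subset of $\mathbb C^n$ that maps real points into $\overline P$.*

*Proof.* If $u$ is smooth and psh on $\mathbb C^n$, Taylor's formula shows that the maximum points of $u+\epsilon|z|^2$ on $\overline\Omega$ lie in $P$. By decreasing approximation, $\sup_{\overline\Omega}u=\sup_{\overline P}u$ for every psh function $u$ on $\mathbb C^n$. So $\overline P$ is not pluripolar. By Josefson's theorem, it is not a countable union of locally pluripolar sets.

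The set $\overline P$ is definable, hence a finite union of real-analytic cells. Complexify local parametrizations of these cells. The image of a holomorphic map of rank less than $n$ is pluripolar, so some parametrization has complex rank $n$ at a real point. Restrict it to a real $n$-plane on which the complex rank is still $n$. Its complexification on a small ball is the required map, and is definable because it is a restricted analytic map. ∎

Below, $E$ is an open ball in $\mathbb R^n$. To *shrink* $E$ is to replace it by a smaller ball, not necessarily concentric.

**Lemma 9.** *Let $A(x,t)\subset\mathbb R^n$, for $x\in E$ and $0<t<1$, be a definable family with $A(x,t')\subset A(x,t)$ for $t'<t$. After shrinking $E$, one of the following holds.*

*(i) For some $\tau>0$, no set $A(x,\tau)$ meets $\{|y|<\tau\}$.*

*(ii) There is a $C^3$ map $\sigma:\overline E\times[0,\epsilon]\to\mathbb R^n$ with $\sigma(x,0)=0$ and $\sigma(x,t)\in A(x,t)$ for $t>0$.*

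*Proof.* Let $E_\tau$ be the set of $x$ for which $A(x,\tau)$ misses $\{|y|<\tau\}$. If some $E_\tau$ has interior, (i) holds. Otherwise the definable set $\bigcup_\tau E_\tau=\bigcup_kE_{1/k}$ is meagre, hence nowhere dense. Shrink $E$ to avoid it.

Now $0\in\overline{A(x,t)}$ for all $x$ and $t$. Choose $\sigma(x,t)\in A(x,t)$ definably with $|\sigma|<t^4$. The set where $\sigma$ is not $C^3$ has dimension at most $n$, so its frontier has dimension less than $n$. After shrinking, $\sigma$ is $C^3$ on $E\times(0,\epsilon]$.

Let $f$ be any continuous definable function on $E\times(0,\epsilon]$. The frontier of the graph of $f/(1+|f|)$ has dimension at most $n$. So for $x$ outside a nowhere dense set, the cluster set of $f$ at $(x,0)$ is finite. Being connected, it is a point. After shrinking $E$, the function $f$ therefore extends continuously to $\overline E\times[0,\epsilon]$, with values in $[-\infty,\infty]$.

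Suppose that $f$ is $C^1$ with boundary value $0$ at $t=0$, and apply this remark to its derivatives. Then $\partial_{x_i}f$ has boundary value $0$, by the mean value theorem. So does $t\partial_tf$, because $\int_0dt/t$ diverges.

Apply this repeatedly, starting with the components of $\sigma/t^3$. All derivatives of $\sigma$ of order at most three then tend uniformly to $0$ as $t\to0$. This gives (ii). ∎

The next lemma uses Bishop's method of analytic discs.

**Lemma 10.** *Let $V\subset\mathbb C^n$ be open and pseudoconvex, and let $x_*$ be the centre of $E$. Let $h:\overline E\times[0,\epsilon]^2\to\mathbb R^n$ be $C^3$, with $h(x,0,0)=0$ and*
$$x+ih(x,s,t)\in V\qquad\text{for }(s,t)\ne(0,0).$$
*Then there are $v\in\mathbb R^n$ and $c>0$ such that*
$$x+i\big(h(x,0,t)+\rho v'\big)\in V$$
*whenever $|x-x_*|\le c$, $|v'-v|\le c$, $0<t\le c$ and $0\le\rho\le c$. If $h(x,s,0)=sv_0$, one can take $v=v_0$.*

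*Proof.* Assume $x_*=0$. Let $\mathcal H$ be the Sobolev space $W^{2,2}$ of maps from the unit circle to $\mathbb R^n$. For $y\in\mathcal H$, let $\hat y$ be the holomorphic map on the disc with $\operatorname{Im}\hat y=y$ on the circle and $\operatorname{Re}\hat y(1)=0$. Fourier series show that $y\mapsto\operatorname{Re}\hat y$ is bounded on $\mathcal H$, and that $y\mapsto\hat y$ is bounded into $C^1$ of the closed disc. Put $\ell(y)=-\operatorname{Im}\hat y'(1)$, and use the same notation for scalar functions.

Choose smooth functions $\alpha,\beta$ from the circle to $[0,1]$ with $\alpha(1)=0$, $\beta\not\equiv0$, and $\alpha=1$ on the support of $\beta$. By Hopf's lemma, $\ell(\alpha)>0$ and $\ell(\beta)>0$. For small $x,a\in\mathbb R^n$ and $\kappa,t\ge0$, consider the equation
$$y=h(x+\operatorname{Re}\hat y,\ \kappa\alpha,\ t)+\beta a. \tag{8}$$
The function $(x,\zeta)\mapsto h(x,\kappa\alpha(\zeta),t)$ tends to $0$ in $C^3$ as $\kappa,t\to0$. So the right side of (8) is a contraction of a fixed small ball in $\mathcal H$, with Lipschitz constant tending to $0$ as $\kappa,t\to0$.

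The solution is continuous in all parameters. As $\kappa,t\to0$ it satisfies $y_a-y_{a'}=\beta(a-a')+o(1)|a-a'|$. Fix $\kappa>0$ so small that $a\mapsto\ell(y_a)$ is injective for all small $x$ and $t$.

We claim that the discs $A=x+\hat y$ lie in $V$ for $t>0$ and small $a$. At boundary points where $\beta=0$, they lie in $V$ by hypothesis. Where $\beta\ne0$, they lie within $|a|$ of the compact set
$$\{x'+ih(x',\kappa,t'):x'\in\overline E,\ 0\le t'\le\epsilon\}\subset V.$$
Now deform $a$ to $0$, and then $\kappa$ to $0$. The boundaries stay in $V$, and the last disc is constant. The continuity principle for pseudoconvex sets proves the claim.

For $\rho>0$ define $\Psi_{\rho,t}(x,a)=(x',v')$ by
$$A(1-\rho)=x'+i\big(h(x',0,t)+\rho v'\big).$$
We have $A(1)=x+ih(x,0,t)$, and $A$ varies continuously in $C^1$. So $\Psi$ extends continuously to $\rho=0$, with $\Psi_{0,0}(x,a)=(x,\ell(y))$. This last map is injective.

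Write $\Psi_{0,0}(0,0)=(0,v)$. By invariance of domain and Brouwer's theorem, the images of $\Psi_{\rho,t}$ contain a fixed neighbourhood of $(0,v)$ for all small $\rho$ and $t$. This proves the first assertion.

If $h(x,s,0)=sv_0$, then $v=\kappa\ell(\alpha)v_0$, and we rescale $\rho$. ∎

**Proposition 11.** *Let $V\subset\mathbb C^n$ be definable, open and pseudoconvex, and let $0\le\theta<\pi/2$. After shrinking $E$, the set $U=\{x+iy:x\in E,\ |y|<\eta\}$ is a $\theta$-patch for $V$ for all small $\eta>0$.*

*Proof.* **Step 1.** Call $z\in V$ *$t$-good* if there is $v\in\mathbb R^n$ with $|v|\le1/t$ such that $z+i\rho v'\in V$ for $0\le\rho\le t$ and $|v'-v|\le t$. Apply Lemma 9 to
$$A(x,t)=\{y:x+iy\in V\text{ is not }t\text{-good}\}.$$
In case (ii), Lemma 10 with $h=\sigma(x,s+t)$ shows that $x_*+i\sigma(x_*,t)$ is $t$-good for small $t$. This is a contradiction, so (i) holds for some $\tau$.

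Take a finite $\tau/2$-net in the ball of radius $1/\tau$. For small $\eta$, the set $V\cap U$ is covered by the sets
$$V_v=\{z:z+i\rho v'\in V\text{ for }0\le\rho\le\tau,\ |v'-v|\le\tau/2\},$$
with $v$ in the net.

**Step 2.** For each $v$ in turn, apply Lemma 9 to $A(x,t)=\{y:x+iy\in V_v\}$. In case (i), $V_v$ misses $U$ for small $\eta$, and we discard $v$.

In case (ii), each $x\in E$ has arbitrarily small $y$ with $x+iy\in V_v$. Writing $\rho v'=y+\rho(v'-y/\rho)$, we get
$$x+i\rho v'\in V\qquad\text{for }x\in E,\ 0<\rho\le\tau,\ |v'-v|<\tau/2. \tag{9}$$

**Step 3.** For each remaining $v$, put
$$O_v=\{z:z+i[0,\tau]v\subset V\},\qquad Q_v=\{(a+i)v:a\in\mathbb R,\ |a|\le\tan\theta\}.$$
The set $O_v$ is open and contains $V_v$. We claim that, after shrinking $E$, there is $c\in(0,\tau]$ such that for small $\eta$,
$$z+\rho w\in V\qquad\text{for }z\in O_v\cap U,\ 0\le\rho\le c,\ \operatorname{dist}(w,Q_v)\le c. \tag{10}$$

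Let $A(x,t)$ consist of those $y$ for which $x+iy\in O_v$, but $x+iy+\rho w\notin V$ for some $\rho\in[0,t]$ and some $w$ within $t$ of $Q_v$. Case (i) of Lemma 9 is the claim.

In case (ii), the map $h=\sigma(x,t)+sv$ satisfies the hypotheses of Lemma 10, by (9) and the definition of $O_v$. For $\rho>0$ and $w$ as above, write
$$x_*+i\sigma(x_*,t)+\rho w=x'+i\big(\sigma(x',t)+\rho v'\big),\qquad x'=x_*+\rho\operatorname{Re}w.$$
As $t\to0$ we have $d_x\sigma\to0$ uniformly, so $x'\to x_*$ and $v'\to v$, uniformly in $\rho$ and $w$. By Lemma 10, all these points lie in $V$ for small $t$. This contradicts $\sigma(x_*,t)\in A(x_*,t)$, and proves (10).

**Step 4.** Take one $c$ for all $v$, and take $\eta<c\tau/2$ small. Since (10) allows $w$ to vary in a neighbourhood of $Q_v$, it implies
$$\overline{O_v\cap U}+\rho Q_v\subset V\qquad(0<\rho\le c). \tag{11}$$

Let $z\in V\cap U$ lie in $\overline{O_v\cap U}$. Then $z+i\rho v\in V$ for $0<\rho\le c$ by (11), and for $c\le\rho\le\tau$ by (9). So $z\in O_v$.

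The finitely many sets $O_v\cap U$ are therefore open and closed in $V\cap U$, and they cover it. Their successive differences form a partition into open sets. By (11), each piece satisfies (4) with the vector $iv$. ∎

**Proof of Theorem B(1).** Take $\Phi$ from Lemma 8. Apply Proposition 11 to $V=\Phi^{-1}(\Omega)$ and a small real ball $E$ about $0$. For each $\theta$, the set $\Phi(U)$ is a $\theta$-patch for $\Omega$. It is open and meets $\overline P$, so it meets $P$. Proposition 6 applies. ∎

## 8. Proof of Corollary D

(1) By Theorem B it suffices to show that $\Omega$ is pseudoconvex. If it is not, there is a Hartogs figure $H\subset\Omega$ whose associated embedded polydisc $\hat H\subset\mathbb C^n$ is not contained in $\Omega$.

Let $\pi:\Omega\to M=\Gamma\backslash\Omega$ be the covering, and let $\overline M$ be a projective closure. By Levi's theorem, $\pi|_H$ extends to a meromorphic map $\hat H\dashrightarrow\overline M$. Let $A$ be the analytic set where this map is undefined or takes values outside $M$. It misses $H$, so it has codimension at least two.

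Hence $\hat H\setminus A$ is simply connected, and the map lifts to a map $\hat H\setminus A\to\Omega$ equal to the identity on $H$. The lift is then the identity everywhere. It follows that $\hat H\setminus\Omega=A\ne\emptyset$.

Each $\gamma\in\Gamma$ extends across $A$ with nowhere vanishing Jacobian, and sends $A$ into $\partial\Omega$. Fix a smooth point $a\in A$. Then every $\gamma(a)$ lies in the set $T$ of points near which $\partial\Omega$ is a complex submanifold.

The set $T$ is semialgebraic. It is a finite union of Nash cells whose algebraic parametrizations have complex rank less than $n$. So some nonzero holomorphic polynomial $Q$ vanishes on $T$.

By Lemma 1(a), $\sup_\gamma|Q\circ\gamma|$ is the constant $\sup_\Omega|Q|>0$. By the maximum principle, some sequence $Q\circ\gamma_j$ converges on $\Omega$ to a nonzero constant. By Vitali's theorem it converges to that constant on $\hat H$. This contradicts $Q(\gamma_j(a))=0$.

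(2) Teichmüller space is Stein and is a Galois cover of a quasi-projective manifold, namely a moduli space with level structure. In dimension at least two its automorphism group is discrete, by the theorems of Royden and Earle–Kra (see [KLW, §1]). So it is not symmetric, and Theorem B excludes both kinds of realization. ∎
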